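\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Const}[Thm]{Construction}
\newtheorem{Step}{Step}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Mk}{\overline{M}_{k}}
\newcommand{\MBB}{\overline{M}^{\rm BB}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Chow}{Chow}
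\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Rig}{Rig}
\DeclareMathOperator{\Src}{Src}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Canonical compactifications of Calabi-Yau moduli]
{Rigid limits of Calabi-Yau varieties, \\ canonical moduli compactifications, \\ and their toroidal structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every normal moduli space of polarized klt Calabi-Yau varieties, we construct a canonical tower of projective compactifications, without choosing any divisor. Their points parametrize, up to finite ambiguity, the finite sets of semi-log-canonical limits with finite automorphism groups. For Calabi-Yau manifolds, they are dominated by toroidal blow ups of any normal crossing compactification, and they are semitoroidal for K3 surfaces and hyperK\"ahler manifolds. We also prove Odaka's conjecture that the Baily-Borel boundary parametrizes minimal log canonical centers.
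\end{abstract}

\maketitle

\section{Introduction}

A degenerating family of polarized Calabi-Yau varieties usually has many semi-log-canonical (slc) limits, and none of them is preferred. The standard way to obtain a compact moduli space is to mark a divisor. The outcome depends on the marking, and for most moduli spaces no natural marking is known. In \cite[\S 1.2]{Od1}, Odaka asked for canonical compactifications which need no divisor.

This paper constructs such compactifications in every dimension. We keep all the limits instead of selecting one. For a given power of the polarization there turn out to be finitely many, and those with finite automorphism groups correspond to the irreducible components of one algebraic cycle.

\subsection{Summary}

Let $\M$ be an irreducible normal moduli stack of polarized klt Calabi-Yau varieties $(X,L)$, with coarse moduli variety $M$. The precise setting is in \S\ref{notation.sec}.

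\subsubsection*{Contents of \S\ref{rigid.sec} (Rigid limits)}

Fix $k>0$ with $H^{0}(X,kL)\neq 0$, and let $\gamma\colon\Delta^{*}\to\M$ be a one parameter degeneration. Each family of divisors in $|kL|$ over a finite cover of $\Delta^*$ has a stable pair limit $(Y,D)$. We forget the divisor, and call the polarized slc Calabi-Yau variety $(Y,\OO_{Y}(D))$ a \emph{limit of level $k$}. It is \emph{rigid} if its automorphism group is finite. Let $\Lim_{k}(\gamma)$ be the set of isomorphism classes of limits of level $k$.

\begin{Ex}[Elliptic curve case]
For a degeneration of elliptic curves with $j\to\infty$, the limits of level $k$ are the cycles of $m\le k$ rational curves, with an ample line bundle of total degree $k$. The automorphism group of such a limit has dimension $m-1$. So the only rigid limit is the irreducible nodal curve, which is the usual boundary object of the $j$-line.
\end{Ex}

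Our first theorem treats the general case.

\begin{Thm}[Canonical compactification]\label{main1}
There is a normal projective compactification $M\subset\Mk$ with the following properties.
\begin{enumerate}[(i)]
\item\label{m.fin} For any degeneration $\gamma$, the set $\Lim_{k}(\gamma)$ is finite, contains a rigid limit, and depends only on the point $s=\gamma(0)\in\Mk$. We write $\Rig_{k}(s)$ for the subset of rigid limits.
\item\label{m.eff} {\rm (Effectivity)} The map $s\mapsto\Rig_{k}(s)$ has finite fibers.
\item\label{m.can} {\rm (Canonicity)} Any normal compactification of $M$ on which $\Lim_{k}(\gamma)$ depends only on the limit point of $\gamma$ dominates $\Mk$. Also, $\overline{M}_{mk}$ dominates $\Mk$ for all $m>0$.
\item\label{m.fam} {\rm (Universal family)} There are a normal scheme $E$ of finite type, a quasi-finite universally open surjection $E\to\Mk$, and a flat family of polarized slc Calabi-Yau varieties over $E$, whose fibers at the points above $s$ are exactly the members of $\Rig_{k}(s)$.
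\end{enumerate}
\end{Thm}

By \eqref{m.fin} and \eqref{m.can}, $\Mk$ is the smallest normal compactification whose points determine the limits of level $k$. This characterizes it.

\subsubsection*{Contents of \S\ref{tor.sec} (Toroidal structure)}

The construction of $\Mk$ uses no Hodge theory. Nevertheless, $\Mk$ has the same extension property as a toroidal compactification of a Shimura variety.

\begin{Thm}[cf.\ Theorem \ref{ext}]\label{main2}
Let $S$ be a smooth variety with a simple normal crossing divisor $\Sigma$. Let $S\setminus\Sigma\to\M$ be a family of smooth varieties with trivial canonical bundles. Then the rational map $S\dashrightarrow\Mk$ becomes a morphism after a \emph{toroidal} blow up of $(S,\Sigma)$.
\end{Thm}

\begin{Cor}[cf.\ Corollary \ref{herm}]
For polarized K3 surfaces or hyperK\"ahler manifolds, of any deformation type and degree, every $\Mk$ is a semitoroidal compactification of the corresponding arithmetic quotient.
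\end{Cor}

\subsubsection*{Contents of \S\ref{BB.sec} (Baily-Borel boundary)}

Let $\MBB$ be the Baily-Borel compactification of $M$, that is, the ample model of the Hodge line bundle. It exists by Bakker-Filipazzi-Mauri-Tsimerman \cite{BFMT}. We prove \cite[Conjecture B.6]{Od1} for it.

\begin{Thm}[Parametrizing minimal log canonical centers]\label{main3}
There is a natural morphism $\Mk\to\MBB$. Consider a minimal log canonical center of a dlt minimal model of a degeneration $\gamma$, with its different. Its crepant birational class depends only on the point $\gamma(0)\in\MBB$.
\end{Thm}

\subsubsection*{On the weak K-moduli conjecture}
Conjecture 1.8 of \cite{Od1} asks for a proper stack compactifying $\M$ with an effective family of slc Calabi-Yau varieties. It also predicts domination by a toroidal compactification in the Hermitian symmetric case. Theorem \ref{main1} and Corollary \ref{herm} give versions of these statements in which the family is \emph{finitely valued} along the boundary. We do not prove that a single valued effective family exists, so that conjecture is not settled here in its original form.

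\subsection{Some background and history}

\subsubsection*{Compactifications with divisors}
Alexeev \cite{Ale} compactified $A_{g}$ by means of the theta divisor. Alexeev-Engel \cite{AE} introduced recognizable divisors on K3 surfaces, found one in every degree, and proved that the resulting compactifications have semitoroidal normalizations. Odaka \cite{Od2} gave another approach to semitoroidality through log minimality. In higher dimensions, Birkar \cite{Bir2} recently obtained compactifications from functorial rules for choosing a divisor. His main rule applies to the jet-stable locus, on which $h^{0}$ of the polarization must be a suitable binomial coefficient. Varieties polarized by a boundary divisor are treated in \cite{ABB,BL}.

One can also let the divisor run over the whole linear system, as Laza \cite{Laz} did for K3 surfaces of degree two. This gives the projective moduli spaces of Koll\'ar-Xu \cite{KX} and Birkar \cite{Bir1}, which compactify a projective bundle over $\M$ rather than $\M$ itself. They are our main input. We pass from them to $M$ by the idea of Kapranov's Chow quotient \cite{Kap}, with linear systems in place of orbits.

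\subsubsection*{Hodge theoretic background}
The identification of logarithmic deformations with a limit Hodge group, used in \S\ref{tor.sec}, is classical for normal crossing Calabi-Yau varieties (cf.\ \cite{KN}). We observe that the implication we need only involves codimension one points, so it holds for all slc limits.

Shokurov predicted a description of the Baily-Borel boundary by minimal log canonical centers. The introduction of \cite{BFMT} remarks, without pursuing it, that this holds up to finite ambiguity. Our proof of Theorem \ref{main3} rests on the theorems of Ambro and Koll\'ar which are also used there.

\subsection{Notation and Conventions}\label{notation.sec}

We work over $\C$. A \emph{Calabi-Yau variety} is a connected projective slc variety $Y$ of dimension $n$ with $K_{Y}\sim_{\Q}0$. A \emph{family} of them is a flat projective locally stable morphism $\Y\to T$ with such fibers and with $K_{\Y/T}\sim_{\Q,T}0$.

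A \emph{divisor} on $Y$ is an integral Weil divisor with no component in ${\rm Sing}\,Y$. A \emph{divisorial sheaf} is an $S_{2}$ sheaf $A$ which is invertible in codimension one, and $A^{[m]}$ denotes its $m$-th reflexive power. We write $a(v;W,B)$ for log discrepancies, $\Delta\ni0$ for the germ of a smooth algebraic curve, and $\Delta^{*}=\Delta\setminus\{0\}$.

Throughout, $\M$ is an irreducible normal separated Deligne-Mumford stack of finite type, with quasi-projective coarse space $M$. It carries a family $\X\to\M$ of klt Calabi-Yau varieties with a relatively ample class $L\in\Pic_{\X/\M}(\M)$. We assume that each isomorphism class $(X,L)$ occurs at only finitely many points of $M$. By Kawamata-Viehweg vanishing,
\[
r:=h^{0}(X,kL)-1
\]
is constant on $\M$, and we assume $r\ge0$.

\section{Degenerations and their rigid limits}\label{rigid.sec}

\subsection{Basics of stable pairs}

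A \emph{stable pair} $(Y,D)$ is a Calabi-Yau variety with an effective ample $\Q$-Cartier divisor such that $(Y,\epsilon D)$ is slc for $0<\epsilon\ll1$. The last condition means that $D$ contains no log canonical center. A \emph{stable family} is a family of Calabi-Yau varieties over a reduced base, with a $\Q$-Cartier relative Mumford divisor, whose fibers are stable pairs.

\begin{Thm}[{\cite{KX}, \cite[Theorem 1.14]{Bir1}; see also \cite{Kol23}}]\label{KX.thm}
Stable pairs with fixed $n$ and $(D^{n})$ form a proper Deligne-Mumford stack with a projective coarse moduli space $P$.
\end{Thm}

In particular, stable pairs have finite automorphism groups, and a stable family over $\Delta^{*}$ extends over $\Delta$ after a finite base change. Any variety mapping to $P$ has a finite normal cover over which the map comes from a stable family. We fix $(D^{n})=k^{n}(L^{n})$.

\begin{Lem}\label{roots}
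Let $B$ be a line bundle on a Calabi-Yau variety $Y$, and let $m>0$. Up to isomorphism, there are finitely many divisorial sheaves $A$ with $A^{[m]}\simeq B$.
\end{Lem}

\begin{proof}
Dividing by one solution, we may assume $B=\OO_{Y}$. Let $Y^{o}$ be the locus of smooth points and double normal crossing points. The sheaf $A$ is invertible on $Y^{o}\setminus Z$ for a closed subset $Z$ of codimension at least two. It is determined by a $\mu_{m}$-torsor on $Y^{o}\setminus Z$.

A small analytic neighborhood of a point of $Y^{o}$ stays connected and simply connected when $Z$ is removed. At a double point this follows from van Kampen's theorem, since the two branches stay simply connected and their intersection stays connected. So the torsor extends to $Y^{o}$, and $H^{1}(Y^{o},\mu_{m})$ is finite.
\end{proof}

Let $(Y,D)$ be a stable pair, put $A=\OO_{Y}(D)$, and take $m$ with $mD$ Cartier. Let $\Aut(Y,A)$ be the group of $g\in\Aut(Y)$ with $g^{*}A\simeq A$. By Lemma \ref{roots}, it has finite index in the linear algebraic group $\Aut(Y,A^{[m]})$, so it is a union of connected components. We call $(Y,A)$ \emph{rigid} if this group is finite.

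Let $|A|^{o}\subset\PP H^{0}(Y,A)$ be the open set of sections $\sigma$ such that $\sigma^{m}$ vanishes identically on no irreducible component and on no log canonical center. It parametrizes the divisors $D'\sim D$ for which $(Y,D')$ is stable. We write
\[
\Gamma(Y,A)\subset P
\]
for the image of the classifying morphism $|A|^{o}\to P$. By definition, two such sets are disjoint unless the polarized varieties are isomorphic.

\begin{Lem}\label{dim}
The set $\Gamma(Y,A)$ is irreducible and constructible, and
\[
\dim\Gamma(Y,A)=h^{0}(Y,A)-1-\dim\Aut(Y,A).
\]
If $Y$ is klt, then $(Y,A)$ is rigid.
\end{Lem}

\begin{proof}
The fibers of $|A|^{o}\to P$ are the orbits of $\Aut(Y,A)$. The stabilizers are automorphism groups of stable pairs, hence finite. This gives the formula.

If $Y$ is klt, then $|A|^{o}$ is the whole projective space. A subgroup $\mathbb{G}_{a}$ or $\mathbb{G}_{m}$ of $\Aut(Y,A)$ would have a fixed point on it, which contradicts the finiteness of stabilizers.
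\end{proof}

\begin{Lem}\label{nojump}
Let $(\Y,\DD)\to T$ be a stable family over an irreducible variety, and put $A_{t}=\OO_{Y_{t}}(D_{t})$. The set of $t$ with $(Y_{t},A_{t})$ rigid is open. If $(Y_{t},A_{t})\simeq(Y,A)$ for general $t$, then this holds for every $t$ with $(Y_{t},A_{t})$ rigid.
\end{Lem}

\begin{proof}
For sufficiently divisible $m$, the complete linear systems $|mD_{t}|$ define, locally on $T$, a morphism to a Hilbert scheme. A fiber is rigid if and only if its stabilizer in ${\rm PGL}$ is finite. This is an open condition.

For the second assertion, replace $T$ by the rigid locus. An orbit of dimension $\dim{\rm PGL}$ does not lie in the boundary of another orbit, so $T$ maps into a single orbit. After a finite cover we may thus assume $\Y=Y\times T$ and $mD_{t}\in|A^{[m]}|$.

For a root $A'$ of $A^{[m]}$, the condition $A_{t}\simeq A'$ says that $mD_{t}$ lies in the image of the power map $\PP H^{0}(A')\to\PP H^{0}(A^{[m]})$. This is a closed condition. There are finitely many roots by Lemma \ref{roots}, so one of them occurs for all $t$.
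\end{proof}

\subsection{Limits of a degeneration}

\begin{Def}
A \emph{degeneration} is a morphism $\gamma\colon\Delta^{*}\to\M$. A \emph{filling of level $k$} is a stable family $(\Y,\DD)\to\Delta'$ over a finite cover of $\Delta$, whose restriction to $\Delta'^{*}$ is the pullback of $\X$ with a family of members of $|kL|$. If $(Y,D)$ is its central fiber, then $(Y,\OO_{Y}(D))$ is a \emph{limit of level $k$} of $\gamma$.
\end{Def}

\begin{Lem}\label{fill}
Let $\gamma$ be a degeneration.
\begin{enumerate}[(i)]
\item\label{lift} If $(Y,A)\in\Lim_{k}(\gamma)$, then $h^{0}(Y,A)=r+1$. For every $D'\in|A|^{o}$, the pair $(Y,D')$ is the central fiber of a filling of $\gamma$.
\item\label{count} The set $\Lim_{k}(\gamma)$ is countable.
\end{enumerate}
\end{Lem}

\begin{proof}
\eqref{lift}: Let $f\colon(\Y,\DD)\to\Delta'$ be a filling which gives $(Y,A)$. The pair $(\Y,Y)$ is lc, $Y$ is Cartier, and $\Y\setminus Y$ is klt. Hence $\Y$ is klt.

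The sheaf of a $\Q$-Cartier Weil divisor on a klt variety is Cohen-Macaulay \cite[Corollary 5.25]{KM}. So $\OO_{\Y}(\DD)|_{Y}$ is $S_{2}$, and therefore equals $A$. Kawamata-Viehweg vanishing gives $R^{i}f_{*}\OO_{\Y}(\DD)=0$ for $i>0$. Thus $H^{0}(Y,A)$ is the fiber at $0$ of the vector bundle $f_{*}\OO_{\Y}(\DD)$, which has rank $r+1$. In particular $D'$ lifts to a divisor $\DD'\sim\DD$, and $(\Y,\DD')$ is a filling.

\eqref{count}: Two covers of $\Delta$ with the same ramification index have isomorphic henselizations. So it suffices to count the polarized models which come from fillings over one such henselization, with uniformizer $t$. Fix one filling $(\Y,\DD)$, and let $(\Y',\DD')$ be another.

For divisible $m$, choose generators $\omega$ and $\omega'$ of the $m$-th powers of their relative canonical sheaves. We can arrange $\omega'=t^{e}\omega$ on the common generic fiber. Then for any divisorial valuation $v$,
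\[
a(v;\Y',Y')=a(v;\Y,Y)+\frac{e}{m}\,v(t).
\]
Both pairs are lc. A component of $Y$ gives $e\ge0$, and a component of $Y'$ gives $e\le0$. So the two pairs are crepant birational, and the components $Y'_{i}$ of $Y'$ are log canonical places of $(\Y,Y)$. There are countably many such places, since they are monomial on a fixed log resolution.

The divisor $\DD'$ is linearly equivalent to the closure of the generic fiber of $\DD$ plus $\sum b_{i}Y'_{i}$, with $b_{i}\in\Z$. The valuations $\ord_{Y'_{i}}$ and the integers $b_{i}$ determine the graded ring $\bigoplus_{l}H^{0}(\Y',l\DD')$. As $\DD'$ is relatively ample, they determine $(\Y',\OO_{\Y'}(\DD'))$.
\end{proof}

\subsection{Construction of the compactification}

We use the Chow variety $\Chow_{r}(P)$ of effective $r$-cycles on $P$ \cite[I.3]{Kol96}. Its connected components are projective.

\begin{Const}\label{const}
For $(X,L)\in M$, the classifying morphism $\Phi\colon|kL|\to P$ is finite by Lemma \ref{dim}. We set
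\[
c(X,L):=\Phi_{*}\big[\,|kL|\,\big]\in\Chow_{r}(P).
\]
Over a normal variety which is finite and surjective over $\M$, these cycles are the push forwards of the fibers of a smooth projective family. So they define a morphism on that variety. It descends to a morphism $c\colon M\to\Chow_{r}(P)$, since $M$ is normal.

The support of $c(X,L)$ is $\Gamma(X,kL)$, which determines $(X,kL)$. Hence $c$ is quasi-finite by Lemma \ref{roots}. We define $\Mk$ as the normalization of $\overline{c(M)}$ in the function field of $M$. It is projective, and it contains $M$ as an open subset by Zariski's main theorem.
\end{Const}

For $s\in\Mk$, let $\CC_{s}\subset P$ be the support of the corresponding cycle. It has pure dimension $r$. These supports form a closed subset $\CC\subset\Mk\times P$. Supports of effective cycles vary continuously: the pullback of $\CC$ to an irreducible variety is the closure of its part over any dense open subset. In particular, $\CC$ is irreducible.

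\begin{Prop}[Decomposition of the limit cycle]\label{decomp}
For a degeneration $\gamma$ with $\gamma(0)=s\in\Mk$, we have
\[
\CC_{s}=\bigsqcup_{(Y,A)\in\Lim_{k}(\gamma)}\Gamma(Y,A).
\]
The union is finite. The map $(Y,A)\mapsto\overline{\Gamma(Y,A)}$ is a bijection from the rigid limits to the irreducible components of $\CC_{s}$.
\end{Prop}

\begin{proof}
The central fiber of any filling lies in $\CC_{s}$, because $\CC$ is closed. By Lemma \ref{fill}\eqref{lift}, $\CC_{s}$ therefore contains each $\Gamma(Y,A)$.

Conversely, take $y\in\CC_{s}$. By continuity of supports, the pullback of $\CC$ to $\Delta$ contains a curve through $(0,y)$ which dominates $\Delta$. After a finite base change, its punctured germ comes from a family of members of $|kL|$. Extend this to a stable family by Theorem \ref{KX.thm}. The result is a filling with central fiber $y$. This proves the equality.

By Lemma \ref{fill}\eqref{count}, we have a countable partition of $\CC_{s}$ into nonempty constructible sets. A complex variety is not a countable union of proper closed subsets. So every irreducible closed subset of $\CC_{s}$ has a dense open subset lying in one piece. By Noetherian induction, the partition is finite.

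Finally, Lemmas \ref{dim} and \ref{fill}\eqref{lift} give
\[
\dim\Gamma(Y,A)=r-\dim\Aut(Y,A).
\]
Since $\CC_{s}$ has pure dimension $r$, a piece is dense in an irreducible component exactly when $(Y,A)$ is rigid.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1} \eqref{m.fin}--\eqref{m.can}]
By Proposition \ref{decomp},
\[
\Lim_{k}(\gamma)=\{(Y,\OO_{Y}(D))\mid(Y,D)\in\CC_{s}\},
\]
and \eqref{m.fin} follows.

The set $\Rig_{k}(s)$ determines $\CC_{s}$. There are finitely many effective cycles of given support and degree, and $\Mk\to\Chow_{r}(P)$ is finite. This proves \eqref{m.eff}.

For \eqref{m.can}, let $M'$ be a normal compactification of $M$. Assume only that, for each $s'\in M'$, the degenerations tending to $s'$ give finitely many sets $\Lim_{k}(\gamma)$. Let $G\subset M'\times\Mk$ be the closure of the diagonal copy of $M$. Every point of $G$ is the limit point of a degeneration, so $G\to M'$ has finite fibers by \eqref{m.eff}. It is proper and birational, hence an isomorphism. This gives $M'\to\Mk$.

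The assumption holds for $M'=\overline{M}_{mk}$. Indeed, $(Y,A)\in\Lim_{k}(\gamma)$ implies $(Y,A^{[m]})\in\Lim_{mk}(\gamma)$, which leaves finitely many possibilities for $(Y,A)$ by \eqref{m.fin} and Lemma \ref{roots}.
\end{proof}

\subsection{The universal family}

Choose a finite surjection $\CC'\to\CC$ from a normal variety which carries a stable family inducing the map to $P$. The fibers of $p\colon\CC'\to\Mk$ have pure dimension $r$, and each component of $p^{-1}(s)$ maps onto a component of $\CC_{s}$. By Lemma \ref{nojump} and Proposition \ref{decomp}, the rigid locus $\CC'_{\rm rig}$ is open, and dense in every fiber of $p$. Moreover, $(Y,A)$ is constant on the rigid part of each fiber component.

\begin{proof}[Proof of Theorem \ref{main1} \eqref{m.fam}]
For $y\in\CC'_{\rm rig}$, choose $r$ regular functions near $y$ which cut out $y$ set-theoretically in its fiber. A small neighborhood $E_{y}\subset\CC'_{\rm rig}$ of $y$ in their zero locus is quasi-finite over $\Mk$. Each of its components has dimension at least $\dim\Mk$, and so dominates $\Mk$.

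We claim that finitely many $E_{y}$ together meet every component of every fiber of $p$. By Noetherian induction, it is enough to achieve this over a dense open subset of a given irreducible closed subset $Z\subset\Mk$.

Let $G$ be one of the components of $p^{-1}(Z)$ which dominate $Z$. It has dimension $\dim Z+r$. Let $G^{\nu}\to Z'\to Z$ be the Stein factorization of its normalization, so that $G^{\nu}\to Z'$ has irreducible general fibers. Take a smooth point $y$ of $G$ in $\CC'_{\rm rig}$. Near $y$, the set $E_{y}\cap G$ has dimension at least $\dim Z$ and is quasi-finite over $Z$. So it dominates $Z'$, and meets every component of a general fiber of $G\to Z$. This proves the claim.

Let $E$ be the normalization of the disjoint union of these finitely many $E_{y}$, with the pulled back family. The morphism $E\to\Mk$ is equidimensional with normal target, hence universally open by Chevalley's criterion.
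\end{proof}

\begin{Rem}
If $r=0$, then $\Mk$ is the normalized stable pair compactification. For principally polarized abelian varieties and $k=1$, it is thus the second Voronoi compactification \cite{Ale}.

In general, take a dlt minimal model with reduced central fiber and with a relatively ample $\Q$-line bundle extending $L$. By Bertini's theorem, its central fiber is a limit of some level. So the tower $\{\Mk\}_{k}$ records the central fibers of all the polarized models which approximate the galaxies of \cite[\S2]{Od1}.
\end{Rem}

\section{Toroidal structure of the boundary}\label{tor.sec}

Consider a polarizable variation of Hodge structure on the complement of a simple normal crossing divisor $\Sigma\subset S$, with unipotent local monodromy. We write $\mathcal{H}^{p,q}$ for the canonical extensions of its Hodge bundles. The Gauss-Manin connection induces
\[
\theta\colon T_{S}(-\log\Sigma)\to\mathcal{H}om(\mathcal{H}^{n,0},\mathcal{H}^{n-1,1}).
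\]
These objects commute with pullback by morphisms of such pairs $(S,\Sigma)$.

\subsection{Infinitesimal Torelli theorem for the limits}

Let $T$ be a smooth variety and $T_{0}=\{z=0\}$ a smooth irreducible divisor. Let $f\colon(\Y,\DD)\to T$ be a stable family with rigid fibers $(Y_{t},A_{t})$. Assume that the fibers over $T\setminus T_{0}$ are smooth with trivial canonical bundles, and that $R^{n}f_{*}\Q$ has unipotent monodromy around $T_{0}$. A section $\xi$ of $T_{T}(-\log T_{0})$ induces a vector field on $T_{0}$, which we denote by $\bar{\xi}$.

\begin{Prop}\label{torelli}
Suppose that $\theta(\xi)$ vanishes along $T_{0}$. Then there is a dense open subset of $T_{0}$ in which the following holds. Along any sufficiently small integral curve of $\bar{\xi}$, the fibers $(Y_{t},A_{t})$ fall into finitely many isomorphism classes.
\end{Prop}

\begin{proof}
We freely shrink $T$ to an affine neighborhood of the generic point of $T_{0}$. A base change $z=w^{e}$ preserves the assumption and does not affect the conclusion. Put $\Y_{0}=f^{-1}(T_{0})$. It is reduced and $S_{2}$, and $(\Y,\Y_{0})$ is lc.

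\begin{Step}[Volume form]
Take a relative volume form $\Omega$ over $T\setminus T_{0}$. Its divisor on $\Y$ is supported on $\Y_{0}$ and is $\Q$-linearly trivial over $T$. So it is a multiple of $\Y_{0}$, and an integral multiple because $\Y_{0}$ is reduced. After multiplying by a power of $z$, $\Omega$ generates $\omega_{\Y/T}$.
\end{Step}

\begin{Step}[A toroidal open subset]
The fibers of $f$ are nodal in codimension one, and $f$ is smooth outside $\Y_{0}$. So at a general point of a divisorial component of ${\rm Sing}\,\Y_{0}$, the variety $\Y$ has an analytic local equation $xy=z^{a}$. Let $U\subset\Y$ be the open set where $f$ is smooth or has this form, and put $U_{0}=U\cap\Y_{0}$. Then $\Y_{0}\setminus U_{0}$ has codimension at least two in $\Y_{0}$. The morphism $U\to T$ is toroidal, so there is an exact sequence of vector bundles
\begin{equation}\label{logtan}
0\to\Theta_{U}\to T_{U}(-\log U_{0})\to f^{*}T_{T}(-\log T_{0})\to0.
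\end{equation}
Let $\kappa_{U}\in H^{1}(U,\Theta_{U})$ be the image of $\xi$ under the connecting map.

Choose a log resolution of $(\Y,\Y_{0})$ which is an isomorphism outside $\Y_{0}$ and toroidal over $U$. Semistable reduction \cite{KKMS} is obtained from it by a base change and a toroidal modification. So we may assume there is a projective birational morphism $\pi\colon\widetilde{\Y}\to\Y$, still toroidal over $U$, such that $\tilde{f}\colon\widetilde{\Y}\to T$ is semistable. Define $\widetilde{\Theta}$ and $\tilde{\kappa}\in H^{1}(\widetilde{\Y},\widetilde{\Theta})$ as above.

On $\widetilde{U}=\pi^{-1}(U)$, the logarithmic tangent sequence is the pullback of \eqref{logtan}, and $R\pi_{*}\OO_{\widetilde{U}}=\OO_{U}$. Hence $H^{1}(\widetilde{U},\widetilde{\Theta})=H^{1}(U,\Theta_{U})$, and $\tilde{\kappa}$ restricts to $\kappa_{U}$.
\end{Step}

\begin{Step}[Divisibility of the Kodaira-Spencer class]
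By Steenbrink \cite{Ste}, the sheaves $R^{q}\tilde{f}_{*}\Omega^{p}_{\widetilde{\Y}/T}(\log)$ are locally free and equal $\mathcal{H}^{p,q}$. Since $(\Y,\Y_{0})$ is lc, $\Omega$ is a section of $\mathcal{H}^{n,0}$. Griffiths' formula $\theta(\xi)\Omega=\pm\tilde{\kappa}\lrcorner\,\Omega$ holds outside $T_{0}$, hence everywhere by local freeness. As $T$ is affine, our assumption gives
\[
\tilde{\kappa}\lrcorner\,\Omega\in z\cdot H^{1}\big(\widetilde{\Y},\Omega^{n-1}_{\widetilde{\Y}/T}(\log)\big).
\]
On $\widetilde{U}$, the logarithmic form $\Omega$ has no zeros. So contraction with it identifies $\widetilde{\Theta}$ with $\Omega^{n-1}_{\widetilde{U}/T}(\log)$. Restricting to $\widetilde{U}$, we obtain $\kappa_{U}\in z\cdot H^{1}(U,\Theta_{U})$.
\end{Step}

\begin{Step}[Lifting the vector field]
By Step 3, $\kappa_{U}$ maps to zero in $H^{1}(U_{0},\Theta_{U}|_{U_{0}})$. So $\xi$ lifts to a section of $T_{U}(-\log U_{0})|_{U_{0}}$. This section defines a derivation of $\OO_{U_{0}}$ lifting $\bar{\xi}$. It extends to a derivation of $\OO_{\Y_{0}}$, because $\Y_{0}$ is $S_{2}$.

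Since $f$ is proper, the flow of this vector field trivializes $\Y$ analytically along a small integral curve $\tau\mapsto t(\tau)$ of $\bar{\xi}$. By GAGA, the fibers along it are of the form $(Y,A_{\tau})$ for one variety $Y$.
\end{Step}

\begin{Step}[The polarization]
For a smooth fiber $X$, put $q=h^{1}(X,\OO_{X})=h^{0}(X,T_{X})$. Slc singularities are Du Bois, and $h^{1}(\OO)$ is constant in flat projective families with Du Bois fibers (\cite{KK}, \cite[Chapter 6]{Kol13}). So $\dim\Pic(Y)=q$.

On the other hand, restrict $f$ to a smooth curve through $t(0)$ transversal to $T_{0}$. The relative derivations form a vector bundle of rank $q$ on that curve, whose fiber at $t(0)$ injects into $H^{0}(Y,T_{Y})$. So $\dim\Aut(Y)\ge q$.

Take $m$ with $m\DD$ Cartier. By rigidity, each $A_{\tau}^{[m]}\in\Pic(Y)$ has a finite stabilizer in $\Aut(Y)$. Its orbit is therefore open in $\Pic(Y)$. By connectedness, all the $A_{\tau}^{[m]}$ lie in one orbit. Lemma \ref{roots} completes the proof.
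\end{Step}
\end{proof}

\subsection{Extension theorem}

Let $S$ be a smooth variety with a simple normal crossing divisor $\Sigma$. Let $\psi\colon S\dashrightarrow M$ be a rational map whose general value is a smooth variety with trivial canonical bundle. We consider the following condition.

\begin{quote}
$(*)$ There is a polarizable integral variation of Hodge structure $\V$ on $S\setminus\Sigma$ with the following property. On some generically finite cover of a dense open subset of $S$, over which $\psi$ lifts to $\M$, the pullback of $\V_{\Q}$ is a subvariation of the $n$-th cohomology of the fibers which contains $H^{n,0}$.
\end{quote}

In the situation of Theorem \ref{main2}, the whole $n$-th cohomology satisfies $(*)$. So that theorem is a special case of the next one.

\begin{Thm}\label{ext}
Assume $(*)$, and let $g\colon S'\to S$ be the normalized graph of $S\dashrightarrow\Mk$. Then every $g$-exceptional divisor is a log canonical place of $(S,\Sigma)$. Moreover, $g$ is the blow up of an ideal which is locally generated by monomials in the equations of $\Sigma$.
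\end{Thm}

\begin{proof}
The first assertion is local on $S$. It can be checked after a Kummer cover branched along $\Sigma$, since this replaces $S'$ by a finite cover and multiplies log discrepancies by ramification indices. So we may assume that $\V$ has unipotent local monodromy. Write $\psi'\colon S'\to\Mk$ for the induced morphism. The map $(g,\psi')$ is finite.

Suppose that $F$ is an exceptional prime divisor with $a(F;S,\Sigma)>0$. We work near its generic point, where $S'$ and $F=\{z=0\}$ are smooth. Consider the logarithmic differential
\[
dg\colon T_{S'}(-\log F)\to g^{*}T_{S}(-\log\Sigma).
\]
We claim that there is a section $\xi$ of the source such that $dg(\xi)$ vanishes along $F$ and $\bar{\xi}\neq0$.

If $g(F)\not\subset\Sigma$, take any lift of a nonzero vector field tangent to the fibers of $F\to g(F)$.

If $g(F)\subset\Sigma$, note that $\det dg$ vanishes along $F$ to order $a(F;S,\Sigma)>0$. So $dg|_{F}$ has a nonzero kernel, and we let $\xi$ extend a nonzero section of it. Let $x$ be a local equation of $\Sigma$. Along $F$, the pairing of $dg(z\partial_{z})$ with $dx/x$ equals $\ord_{F}(x)>0$. Hence $\xi|_{F}$ is not a multiple of $z\partial_{z}$, which means $\bar{\xi}\neq0$. This proves the claim. In both cases, $g$ is constant along the integral curves of $\bar{\xi}$.

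Let $T$ be the normalization of $(E\times_{\Mk}S')_{\rm red}$, with the stable family pulled back from $E$. It is quasi-finite over $S'$, and each component dominates $S'$ by universal openness. Its general fibers are the smooth varieties given by $\psi$, because $\Rig_{k}(X,L)=\{(X,kL)\}$ on $M$. Replacing the components of $T$ by finite covers, we may assume that $\V_{\Q}$ pulls back generically to a subvariation of the $n$-th cohomology. By semisimplicity it is a direct summand. We may also assume that this cohomology has unipotent monodromy around every divisor $T_{0}\subset T$ dominating $F$.

At the generic point of such a $T_{0}$, the morphism $(T,T_{0})\to(S',F)$ is log \'etale. So $\xi$ lifts uniquely to a logarithmic vector field $\xi_{T}$. Since $\V$ contains $H^{n,0}$, the map $\theta(\xi_{T})$ is the pullback of $\theta_{\V}(dg(\xi))$. It therefore vanishes along $T_{0}$, and Proposition \ref{torelli} applies.

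Shrink $F$ so that its reduced preimage in $T$ is finite \'etale over it, and lies in the open sets given by that proposition. Let $\tau\mapsto s(\tau)$ be a small nonconstant integral curve of $\bar{\xi}$ in $F$. It has finitely many lifts to $T$, and along each of them only finitely many polarized varieties occur.

By Theorem \ref{main1}\eqref{m.fam}, the sets $\Rig_{k}(\psi'(s(\tau)))$ are then contained in one finite set. By Theorem \ref{main1}\eqref{m.eff}, $\psi'(s(\tau))$ takes finitely many values, so it is constant. But $g(s(\tau))$ is also constant. This contradicts the finiteness of $(g,\psi')$, and proves the first assertion.

Since $S$ is smooth, there is an effective exceptional divisor $G=\sum b_{j}F_{j}$ such that $-G$ is $g$-ample. For sufficiently divisible $m$, $S'$ is the blow up of
\[
g_{*}\OO_{S'}(-mG)=\{h\in\OO_{S}\mid\ord_{F_{j}}(h)\ge mb_{j}\text{ for all }j\}.
\]
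Log canonical places of $(S,\Sigma)$ are monomial valuations. So this ideal is monomial.
\end{proof}

\subsection{Locally Hermitian symmetric case}

\begin{Cor}\label{herm}
Suppose that $M$ is birational to an arithmetic quotient $\Gamma\backslash\mathbb{D}$ of a Hermitian symmetric domain, and that its general member is smooth with trivial canonical bundle. Suppose that, for some neat normal subgroup $\Gamma'\subset\Gamma$ of finite index, a variation on $\Gamma'\backslash\mathbb{D}$ satisfies $(*)$. Then $\Mk$ is dominated by a toroidal compactification of $\Gamma\backslash\mathbb{D}$.

These assumptions hold for the moduli of polarized K3 surfaces and of polarized hyperK\"ahler manifolds. In those cases $\Mk$ is a semitoroidal compactification.
\end{Cor}

\begin{proof}
Apply Theorem \ref{ext} to a smooth toroidal compactification of $\Gamma'\backslash\mathbb{D}$ with simple normal crossing boundary \cite{AMRT}. The normal blow up of a monomial ideal corresponds to a $\Gamma'$-admissible subdivision of the fans. Take the common refinement of its finitely many $\Gamma$-translates. The resulting compactification maps to $\Mk$, and so does its quotient by $\Gamma/\Gamma'$. This quotient is a toroidal compactification of $\Gamma\backslash\mathbb{D}$.

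For K3 surfaces and hyperK\"ahler manifolds, the global Torelli theorem makes $M$ birational to an arithmetic quotient of type IV (see \cite{Mar}). Let $\mathbb{H}$ be the tautological variation of weight two on $\Gamma'\backslash\mathbb{D}$. The cup product embeds ${\rm Sym}^{n/2}H^{2}$ into $H^{n}$ \cite{Ver}, so $\V={\rm Sym}^{n/2}\mathbb{H}$ satisfies $(*)$.

By Proposition \ref{toBB} below, $\Mk$ maps to the ample model of the Hodge bundle. Here this is the classical Baily-Borel compactification \cite{Mum}. A normal compactification of a type IV quotient which lies between a toroidal one and the Baily-Borel one is semitoroidal \cite[Theorem 5.14]{AE}.
\end{proof}

\section{Relation with the Baily-Borel compactification}\label{BB.sec}

\subsection{The contraction}

For a stable family $f\colon\Y\to T$, the Hodge $\Q$-line bundle $\lambda=\frac{1}{m}f_{*}\omega_{\Y/T}^{[m]}$, with $m$ divisible, satisfies $K_{\Y/T}\sim_{\Q}f^{*}\lambda$. It commutes with base change, and so descends to $P$.

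\begin{Prop}\label{toBB}
The Hodge bundle extends to a semiample $\Q$-line bundle on $\Mk$, whose pullback to $\CC'$ is $\lambda$. Thus there is a morphism $\beta\colon\Mk\to\MBB$ with connected fibers onto its ample model.
\end{Prop}

\begin{proof}
The stable family over $\CC'$ has klt general fibers, and it stays locally stable after any base change. So its pullback to any resolution of $\CC'$ is an lc-trivial fibration with zero discriminant. Hence its moduli b-divisor is given by the pullbacks of $\lambda$. The moduli b-divisor of an lc-trivial fibration with effective boundary is b-semiample \cite[Theorem 1.5]{BFMT}. So $\lambda$ is semiample on $\CC'$, and hence on the normalization $\CC^{\nu}$ of $\CC$.

The fibers of $\CC^{\nu}\to\Mk$ all have dimension $r$. They are connected, as the general one is irreducible and $\Mk$ is normal. The morphism defined by $\lambda$ contracts the general fiber, since $\lambda$ is trivial on $|kL|$. By the rigidity lemma \cite[Lemma 1.6]{KM}, it contracts every fiber. So it factors through $\Mk$.
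\end{proof}

\subsection{Parametrizing minimal log canonical centers}

Let $h\colon W\to C$ be a projective morphism with connected fibers from a normal variety to a smooth curve. Let $B\ge0$ satisfy $K_{W}+B\sim_{\Q,C}0$, and assume that $(W,B+W_{c})$ is lc for a point $c\in C$. Take a dlt model of this pair and a minimal log canonical center over $c$, with its different.

By Koll\'ar's theory of sources \cite[Theorems 4.40 and 4.45]{Kol13}, the crepant birational class of this klt pair depends only on the crepant birational class of $(W,B+W_{c})$ over $C$. We denote it by $\Src_{c}(W,B)$. In the same way, a projective lc pair $(V,B_{V})$ with $K_{V}+B_{V}\sim_{\Q}0$ has a source $\Src(V,B_{V})$. Parts (i) and (ii) of the next lemma are essentially \cite[Proposition B.4]{Od1}.

\begin{Lem}\label{src}
\begin{enumerate}[(i)]
\item\label{s1} The class $\Src_{c}(W,B)$ depends only on $c$ and on the generic fiber of $(W,B)\to C$.
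\item\label{s2} If $V$ is the normalization of a component of $W_{c}$, with different $B_{V}$, then $\Src_{c}(W,B)=\Src(V,B_{V})$. In particular, it is unchanged by finite base change.
\item\label{s3} Suppose that $(W,B)$ is dlt, and that $Z$ is a log canonical center with connected fibers over $C$ and different $B_{Z}$. Then $\Src_{c}(W,B)=\Src_{c}(Z,B_{Z})$.
\end{enumerate}
\end{Lem}

\begin{proof}
Two such models of one generic fiber are crepant birational near $c$, by the computation in the proof of Lemma \ref{fill}\eqref{count}. This gives \eqref{s1}.

For \eqref{s2} and \eqref{s3}, take a dlt model of $(W,B+W_{c})$ which is an isomorphism over the generic point of the component, respectively of $Z$. By adjunction, the strict transform is a crepant dlt model of $(V,B_{V})$, respectively of $(Z,B_{Z}+Z_{c})$. Its minimal log canonical centers over $c$ are minimal log canonical centers of the ambient dlt pair, with the same differents.
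\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
The morphism is given by Proposition \ref{toBB}. By Lemma \ref{src}\eqref{s1} and \eqref{s2}, all dlt minimal models and all fillings of a degeneration $\gamma$ have the same source. It can be read off from any component of the normalization of any limit, with its conductor. By Theorem \ref{main1}\eqref{m.fin}, it depends only on $s=\gamma(0)\in\Mk$. We denote it by $\Src(s)$, and must show that it is constant on the fibers of $\beta$.

These fibers are connected and projective, and every curve in $\Mk$ is the image of a curve in $\CC'$. So it is enough to consider a smooth projective curve $C\to\CC'$ with $\deg\lambda|_{C}=0$. Let $s(c)\in\Mk$ be the image of $c\in C$, and let $\Y\to C$ be the pulled back family. By Proposition \ref{decomp}, $Y_{c}$ is a limit of the degenerations tending to $s(c)$.

Take a component of the normalization of $\Y$ with its conductor, and let $(W,B)$ be a dlt model of it. Then $(W,B+W_{c})$ is lc for every $c$, so all log canonical centers of $(W,B)$ dominate $C$. Let $Z$ be a minimal one, or $Z=W$ if there is none. By adjunction, $(Z,B_{Z})$ is klt and $(Z,B_{Z}+Z_{c})$ is lc for every $c$.

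In particular, $W$ and $Z$ have reduced fibers over $C$, so their Stein factorizations are \'etale over $C$. After an \'etale base change and a choice of components, both have connected fibers. Lemma \ref{src}\eqref{s2}, applied to the normalized component of $\Y$, and then Lemma \ref{src}\eqref{s3} give
\[
\Src(s(c))=\Src_{c}(W,B)=\Src_{c}(Z,B_{Z}).
\]

The klt-trivial fibration $h\colon(Z,B_{Z})\to C$ has zero discriminant, and $K_{Z}+B_{Z}\sim_{\Q}h^{*}(K_{C}+\lambda)$. So its moduli part has degree zero. By Ambro \cite[Theorem 3.3]{Amb}, after a generically finite base change, such a fibration is generically pulled back from a fibration whose moduli part is big, and the moduli parts are compatible. Degree zero forces the base of the latter to be a point.

Thus, after a finite base change, the generic fiber of $h$ is that of a product $(F,B_{F})\times C$ with $(F,B_{F})$ klt. By Lemma \ref{src}\eqref{s1} and \eqref{s2}, $\Src_{c}(Z,B_{Z})$ is the class of $(F,B_{F})$ for every $c\in C$. This completes the proof.
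\end{proof}

\end{document}
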